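\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{teo}{Theorem}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\newtheorem{nota}[teo]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bx}{{\mathbf x}}

\title{Stability of elliptic fixed points of algebraic\\
area-preserving maps via Normal Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an elliptic fixed point with irrational rotation number of a
polynomial, rational or real algebraic area-preserving map of the plane is always
Lyapunov stable. No twist condition and no arithmetic condition is required. This
settles Birkhoff's stability problem for these maps, whereas for analytic maps its
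answer is negative. The result covers all the maps defined by Noetherian functions,
and it is uniform: for a given complexity, only finitely many roots of unity can be
the multiplier of an unstable elliptic point. The proof takes the eigenvalue as a
parameter and shows that, in a family without twist, the Normal Form obstructions
to periodicity vanish at every root of unity. We give applications to H\'enon maps
and to algebraic billiards.
\end{abstract}

\noindent {\sl 2020 Mathematics Subject Classification:} \texttt{37J25, 37J40,
37G05, 37E30}

\noindent {\sl Keywords:} Elliptic fixed points; Lyapunov stability; Normal Forms;
Linearization; Periodic maps; H\'enon maps; Billiards.

\section{Introduction}

A real analytic map $F$, defined near a fixed point $\bx_0\in\R^2$, will be called
{\it area-preserving} if $(\rho\circ F)\det DF=\rho$ for some positive analytic
density $\rho$. The fixed point is {\it elliptic} if the eigenvalues of $DF(\bx_0)$
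are $\lambda=e^{2\pi i\alpha}\ne\pm1$ and $\overline\lambda$, with $\alpha\in\R$.
We call $\lambda$ its {\it multiplier} and $\alpha$ its {\it rotation number}, and
we say that the point is {\it irrationally elliptic} when $\alpha\notin\Q$. It is
{\it stable} if each neighbourhood of $\bx_0$ contains all the forward orbits that
start close enough to $\bx_0$. Birkhoff's stability problem~\cite{Bi} asks whether
irrationally elliptic points must be stable. In this paper we solve it for
polynomial, rational and algebraic maps.

Two sufficient conditions for stability are known. Moser~\cite{Mo,SM} proved it
when one of the Birkhoff constants $B_1,B_2,\ldots$ of the point is not zero. When
all of them vanish, R\"ussmann~\cite{Ru} proved that $F$ is analytically
linearizable, and hence stable, provided that $\alpha$ is a Brjuno number. For
smooth maps and Diophantine $\alpha$, stability is Herman's last geometric theorem,
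see~\cite{FK1}. In the remaining case, with no twist and no arithmetic condition,
instability does occur. Smooth examples come from the method of Anosov and
Katok~\cite{AK}, and Berger~\cite{Be} has constructed analytic ones. We refer
to~\cite{FK2,He} for surveys of these questions, and to~\cite{Fa,FPSS} for unstable
equilibria in higher dimension. The planar examples are limits of infinitely many
conjugations. As far as we know, it remained open whether a polynomial map, or any
other map given by a closed formula, can behave in this way.

To make precise what a closed formula is we use Noetherian functions~\cite{GK,To}.
A {\it chain} is a vector $Y=(Y_1,\ldots,Y_n)$ of real analytic germs at $\bx_0$
such that
\begin{equation}\label{chain}
\partial_xY=U(Y),\qquad \partial_yY=V(Y),
\end{equation}
for some polynomial maps $U,V:\R^n\to\R^n$. An area-preserving map is {\it
Noetherian}, of {\it complexity} at most $d$, if its two components and $\rho$ are
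the first three members of a chain with $n,\deg U,\deg V\le d$. This class contains
the polynomial, rational and algebraic maps that preserve an algebraic density. It
also contains those whose formulas involve exponential or trigonometric functions,
like the standard map, and it is closed under composition, see
Lemma~\ref{noeth}. So the next result applies to periodic points as well.

\begin{teo}\label{main}
Every irrationally elliptic fixed point of a Noetherian area-preserving map is
stable. In particular this holds for polynomial, rational and real algebraic maps
preserving an algebraic density.
\end{teo}

Theorem~\ref{main} is a consequence of a more precise statement, which also covers
all but finitely many resonances.

\begin{teo}\label{unif}
For each $d$ there are integers $N$ and $p_0\ge 2N+2$ with the following property.
Let $F$ be a Noetherian area-preserving map of complexity at most $d$, with an
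elliptic fixed point whose multiplier satisfies $\lambda^p\ne1$ for
$1\le p\le p_0$. Then either
\begin{enumerate}[(i)]
\item one of the Birkhoff constants $B_1,\ldots,B_N$ is not zero, or
\item $F$ is analytically conjugate to a rotation near the fixed point.
\end{enumerate}
In both cases the point is surrounded by arbitrarily small invariant curves, and it
is stable.
\end{teo}

Our starting point is the method that Cima, Gasull and Ma\~nosa~\cite{CGM}
introduced for a different purpose, that of finding the periodic maps in a
parametric family. They use the eigenvalue at a fixed point as a parameter, and
they regard the resonant coefficients of the Normal Form as algebraic conditions
which any periodic map must satisfy. In their examples these conditions leave
finitely many eigenvalues. We study what happens when they do not. It turns out
that, for real area-preserving maps, the necessary conditions then become
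sufficient.

We denote by $R_\alpha$ the rotation of angle $2\pi\alpha$. A germ $F$ is {\it
periodic} if $F^p=\Id$ for some $p\ge1$. A family $F_t$ of germs at the origin,
with $t$ in an open interval $J$, is {\it analytic} if $F_t(x,y)$ is analytic in a
neighbourhood of $J\times\{0\}$.

\begin{teo}\label{fam}
Let $F_\alpha$, $\alpha\in J$, be an analytic family with $F_\alpha(0)=0$,
$DF_\alpha(0)=R_\alpha$ and $\det DF_\alpha\equiv1$. The following are equivalent:
\begin{enumerate}[(i)]
\item the irrational $\alpha$ for which all the Birkhoff constants of $F_\alpha$
vanish have an accumulation point in $J$;
\item the rational $\alpha$ for which $F_\alpha$ is periodic have an accumulation
point in $J$;
\item $F_\alpha$ is analytically conjugate to $R_\alpha$ for every $\alpha\in J$.
\end{enumerate}
\end{teo}

Thus small divisors play no role in a family without twist. We will see that a
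Noetherian map without twist belongs to such a family, unless its multiplier lies
in a finite set of algebraic numbers. If that multiplier is not a root of unity,
Baker's theorem shows that the rotation number is Diophantine, and R\"ussmann's
result applies.

The numbers $N$ and $p_0$ come from Hilbert's basis theorem, and we do not obtain
explicit values for them.

We give three applications. The first needs no algebraic hypothesis, so it can be
used for Poincar\'e maps of analytic Hamiltonian flows.

\begin{corol}\label{isol}
Let $F_t$, $t\in J$, be an analytic family with $\det DF_t\equiv1$, having an
elliptic fixed point at the origin whose multiplier is not constant. Then the
values of $t$ for which the origin is unstable have no accumulation point in $J$.
\end{corol}

The other two concern situations where alternative (ii) of Theorem~\ref{unif} can
almost always be discarded. A polynomial automorphism of the plane is of {\it
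H\'enon type} if the degrees of its iterates are unbounded. In low degree, its
twist can be checked by computing the first Birkhoff constants. In arbitrary degree
we prove:

\begin{propo}\label{henon}
For each $d$ there are an integer $N$ and a finite set $E$ of algebraic numbers
such that, at any elliptic fixed point with multiplier outside $E$ of a real
polynomial automorphism of H\'enon type and degree $d$, one of $B_1,\ldots,B_N$ is
not zero.
\end{propo}

In particular, an elliptic periodic point of such a map has a non-zero Birkhoff
constant whenever its multiplier is transcendental, as happens for all Liouville
rotation numbers.

Finally, Treschev~\cite{Tr} has constructed formal billiard tables with an elliptic
periodic orbit all of whose Birkhoff constants vanish. Except perhaps for countably
many rotation numbers, such a table cannot be an algebraic oval.

\begin{propo}\label{bill}
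Let $g$ be a real polynomial, and let $\Gamma$ be a compact component of $\{g=0\}$
on which neither $\nabla g$ nor the curvature vanishes. Every irrationally elliptic
periodic orbit of the billiard inside $\Gamma$ is stable. If its multiplier is
transcendental, then it has a non-zero Birkhoff constant.
\end{propo}

\section{Some consequences of the Birkhoff Normal Form}\label{secbnf}

We write $O(n)$ for a series with no terms of degree less than $n$. A map is {\it
linearizable} if it is conjugate to its linear part by a change of variables
tangent to the identity.

After an affine change and a rescaling of $\rho$, an elliptic fixed point satisfies
$\bx_0=0$, $DF(0)=R_\alpha$ and $\rho(0)=1$. Then the change
\begin{equation}\label{darboux}
(x,y)\longmapsto\Big(\int_0^x\rho(s,y)\,ds,\;y\Big)
\end{equation}
is tangent to the identity and reduces the density to $1$. In this section and in
the next one we assume that $\rho\equiv1$.

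The following facts are classical, see~\cite[\S\S23, 34]{SM}. Put $z=x+iy$. If
$\lambda^j\ne1$ for $1\le j\le2k+2$, an area-preserving change tangent to the
identity transforms $F$ into
\begin{equation}\label{bnf}
z\longmapsto\lambda z\exp\big(i(B_1|z|^2+\cdots+B_k|z|^{2k})\big)+O(2k+2).
\end{equation}
The real numbers $B_1,\ldots,B_k$ are the {\it Birkhoff constants}, and they are
invariant under formal changes of this type. If $\alpha$ is irrational and all of
them vanish, then $F$ is formally linearizable.

\begin{teo}[{\bf Moser}]\label{moser}
If $\lambda^j\ne1$ for $1\le j\le2k+2$ and one of $B_1,\ldots,B_k$ is not zero,
then the origin is surrounded by arbitrarily small invariant curves, and it is
stable.
\end{teo}

The computation of $B_k$ only requires ring operations and divisions by integers
and by the numbers $\lambda^j-1$, with $0<|j|\le2k+2$. Clearing denominators and
taking real parts we get
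\begin{equation}\label{bk}
B_k=b_k(F)\prod_{j=1}^{2k+2}|\lambda^j-1|^{-2e_k},
\end{equation}
where $e_k$ is a positive integer and $b_k$ is a universal polynomial, with
rational coefficients, in finitely many Taylor coefficients of $F$. Notice that
$b_k(F)$ is defined for every multiplier.

In the complex coordinates $z=x+iy$, $w=x-iy$, the rotation becomes
$\Lambda=\operatorname{diag}(\lambda,\lambda^{-1})$. Consider a monomial $z^iw^j$
in one of the two components of a map. Its {\it weight} is $k=i-j-1$ in the first
component and $k=i-j+1$ in the second one. The operator
$v\mapsto\Lambda^{-1}v\circ\Lambda$ multiplies it by $\lambda^k$.

\begin{lem}\label{homol}
Let $\mathcal B$ be a commutative $\C$-algebra and let $\lambda\in\mathcal B$ be
invertible. Assume that $F=\Lambda\circ(\Id+g)$, with $g=O(n+1)$ and $n\ge1$, is
formally linearizable over $\mathcal B$. Then there is a polynomial map $v$ over
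$\mathcal B$, whose monomials have non-zero weight and degree between $n+1$ and
$2n$, such that
\begin{equation}\label{hom}
\Lambda^{-1}v\circ\Lambda-v=g+O(2n+1).
\end{equation}
In particular, $g$ has no monomials of weight zero and degree at most $2n$.
\end{lem}

\begin{proof}
Let $F\circ\Psi=\Psi\circ\Lambda$. The Taylor polynomial $\Psi_n$ of degree $n$ of
$\Psi$ commutes with $\Lambda$. Hence $\Psi\circ\Psi_n^{-1}=\Id+u$ also linearizes
$F$, and $u=O(n+1)$. The conjugacy equation reads
$\Lambda^{-1}u\circ\Lambda-u=g\circ(\Id+u)=g+O(2n+1)$. Take as $v$ the sum of the
terms of $u$ of non-zero weight and degree at most $2n$.
\end{proof}

The next result is the form that the periodicity conditions of~\cite{CGM} take for
area-preserving maps.

\begin{corol}\label{percond}
If $F$ is formally linearizable, and in particular if $F$ is periodic, then all its
Birkhoff constants that are defined vanish.
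\end{corol}

\begin{proof}
If $F^p=\Id$, the Montgomery--Bochner map
$\frac1p\sum_{j=0}^{p-1}R_\alpha^{-j}\circ F^j$ conjugates $F$ with $R_\alpha$. Now
suppose that $F$ is formally linearizable and that $B_k$ is its first non-zero
constant. Then~\eqref{bnf} has the form $\Lambda\circ(\Id+g)$ with $g=O(2k+1)$, and
the first component of $g$ contains the term $iB_kz^{k+1}w^k$, of weight zero. This
contradicts Lemma~\ref{homol}.
\end{proof}

\section{Linearization of families via Normal Form Theory}\label{secfam}

The proof of Theorem~\ref{fam} has two steps. First we show that the formal
linearization can be chosen without poles at the rational values of $\alpha$. Then
we bound its coefficients by means of the maximum principle.

\subsection{Vanishing of the resonant terms}

\begin{propo}\label{formal}
Let $\Omega\subset\C$ be an open disc centred on the real axis, and let
$\mathcal O$ be the ring of holomorphic functions of $\alpha\in\Omega$. Let
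$F_\alpha=R_\alpha+O(2)$ be a formal map over $\mathcal O$, real for real $\alpha$,
with $\det DF_\alpha\equiv1$. If all the Birkhoff constants vanish for every
irrational $\alpha\in\Omega\cap\R$, then $F_\alpha$ is formally linearizable over
$\mathcal O$.
\end{propo}

\begin{proof}
Write $R=R_\alpha$, $\lambda=e^{2\pi i\alpha}$ and $\{u,v\}=u_xv_y-u_yv_x$. For a
series $u=O(3)$, let $\phi_u$ be the formal time-one map of $\dot x=u_y$,
$\dot y=-u_x$. We use three standard facts, valid over any $\Q$-algebra. Every
formal map tangent to the identity with Jacobian $1$ equals $\phi_u$ for a unique
$u=O(3)$. Moreover $R^{-1}\circ\phi_u\circ R=\phi_{u\circ R}$. Finally, if
$u,v=O(m)$ with $m\ge3$, the Campbell--Hausdorff formula gives
\begin{equation}\label{bch}
\phi_u\circ\phi_v=\phi_h,\qquad h=u+v+\tfrac12\{u,v\}+O(3m-4).
\end{equation}

We argue by induction on $m\ge3$. Assume that, after an area-preserving change over
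$\mathcal O$ which is tangent to the identity and real for real $\alpha$, we have
$F=R\circ\phi_S$ with $S=O(m)$. For $m=3$ no change is needed. Subscripts will
denote homogeneous parts. In polar coordinates,
\[
S_m=r^m\sum_{|k|\le m}a_k(\alpha)e^{ik\theta},\qquad a_k\in\mathcal O,
\]
where $a_k=0$ unless $k\equiv m \pmod 2$, and $a_{-k}=\overline{a_k}$ for real
$\alpha$.

Fix an irrational $\alpha\in\Omega\cap\R$. The normalization of $R\circ\phi_S$ is
carried out by maps $\phi_u$ with $u$ homogeneous of degree at least $m$, and it
ends at $R$ because the Birkhoff constants vanish. So
$F=\phi_\chi\circ R\circ\phi_\chi^{-1}$ for some $\chi=O(m)$, that is,
$\phi_S=\phi_{\chi\circ R}\circ\phi_{-\chi}$. Since $m<2m-2<3m-4$,
formula~\eqref{bch} yields
\begin{equation}\label{two}
S_m=\chi_m\circ R-\chi_m,\qquad
S_{2m-2}=\chi_{2m-2}\circ R-\chi_{2m-2}-\tfrac12\{S_m,\chi_m\}.
\end{equation}
The first equation says that $a_0=0$ and that, up to a multiple of $r^m$, $\chi_m$
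equals
\begin{equation}\label{xi}
\xi=r^m\sum_{k\ne0}\frac{a_k}{\lambda^k-1}\,e^{ik\theta}.
\end{equation}
Let $\langle\cdot\rangle$ be the average in $\theta$. An integration by parts shows
that $\langle\{u,v\}\rangle=r^{-1}\partial_r\langle u\,\partial_\theta v\rangle$.
Also
\[
\frac{i}{\lambda^k-1}-\frac{i}{\lambda^{-k}-1}=\cot(\pi k\alpha).
\]
Hence, averaging the second equation in~\eqref{two}, we obtain
\begin{equation}\label{key}
\langle S_{2m-2}\rangle=-m\,r^{2m-2}\sum_{k=1}^m
k\,a_k(\alpha)\,a_{-k}(\alpha)\cot(\pi k\alpha).
\end{equation}

The equality $a_0=0$ and equation~\eqref{key} hold for all irrational
$\alpha\in\Omega\cap\R$, so they are identities between meromorphic functions on
$\Omega$. The left-hand side of~\eqref{key} is holomorphic. Therefore the residue
of the sum at any irreducible fraction $p/q\in\Omega$ is zero:
\[
\frac1\pi\sum_{1\le k\le m,\ q\mid k}|a_k(p/q)|^2=0 .
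\]
All the terms are non-negative. So $a_k(p/q)=0$ whenever $q$ divides $k$, for both
signs of $k$. For $k\neq0$, the zeros of $\lambda^k-1$ in $\Omega$ are simple, and
they are precisely these fractions. Thus $a_k/(\lambda^k-1)\in\mathcal O$.

It follows that~\eqref{xi} defines a homogeneous polynomial over $\mathcal O$, real
for real $\alpha$, with $\xi\circ R-\xi=S_m$. By~\eqref{bch},
\[
\phi_\xi^{-1}\circ F\circ\phi_\xi
=R\circ\phi_{-\xi\circ R}\circ\phi_S\circ\phi_\xi=R\circ\phi_{S'},
\qquad S'=O(m+1).
\]
This completes the induction. Since $\phi_\xi=\Id+O(m-1)$, the composition of all
the changes converges as a formal series.
\end{proof}

For $m=3$, formula~\eqref{key} accounts for the familiar pole of $B_1$ at the
resonance $\lambda^3=1$, see~\cite{DMS}. What matters here is that the residues
have the same sign at all orders, so they cannot cancel.

\subsection{Convergence}

When $K$ is a point, the next result is the Diophantine case of R\"ussmann's
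theorem~\cite{Ru}. Its proof is the usual scheme of Brjuno and R\"ussmann that
doubles the order at each step. Complex rotation numbers go back to
Arnold~\cite{Ar}, and P\'erez-Marco~\cite{PM} used the dependence on a complex
parameter to propagate the convergence of normalizing series.

\begin{propo}\label{conv}
Let $K\subset\C$ be compact, and let $\mathcal B$ be the algebra of continuous
functions on $K$ that are holomorphic in its interior. Put
$\lambda=e^{2\pi i\alpha}$ and assume that, for some $\gamma,\tau>0$,
\begin{equation}\label{dio}
|\lambda^k-1|\ge\gamma|k|^{-\tau}\quad\mbox{for all }k\in\Z\setminus\{0\}
\mbox{ and all }\alpha\in\partial K .
\end{equation}
Let $F_\alpha=\Lambda+O(2)$ be holomorphic near $K\times\{0\}\subset\C\times\C^2$
and formally linearizable over $\mathcal B$. Then $F_\alpha$ is holomorphically
linearizable for every $\alpha\in K$.
\end{propo}

\begin{proof}
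We use the maximum norm in $\C^2$, with open balls $D_r$, and the supremum norm
$\|\cdot\|$ in $\mathcal B$. All the estimates are uniform in $\alpha\in K$.

We first describe one step. Suppose that $F=\Lambda\circ(\Id+g)$, where $g=O(n+1)$
has coefficients in $\mathcal B$ and $|g|\le1$ on $D_r$, with $1/2\le r\le1$. Let
$v$ be given by Lemma~\ref{homol}, and put $\tilde v=\Lambda^{-1}v\circ\Lambda$.
By~\eqref{hom}, $\tilde v-v$ is the Taylor polynomial of $g$ of degree $2n$. Let
$g_*$ and $v_*$ be the coefficients in $g$ and $v$ of a monomial of degree
$l\le2n$ and weight $k\ne0$. Then $(\lambda^k-1)v_*=g_*$ and $|k|\le2n+1$. The
function $v_*$ belongs to $\mathcal B$, so it attains its maximum modulus on
$\partial K$. By~\eqref{dio} and Cauchy's inequalities,
\[
\|v_*\|\le\gamma^{-1}(2n+1)^\tau\|g_*\|,\qquad \|g_*\|\le r^{-l}.
\]
Put $\delta=n^{-1/2}$, so that $((r-\delta)/r)^n\le e^{-\sqrt n}$. These bounds,
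together with the Schwarz lemma for $g$, give
\[
|g|,\ |v|,\ |\tilde v|\le Cn^{\tau+2}e^{-\sqrt n}\le\delta/4
\quad\mbox{on }D_{r-\delta},
\]
for $n\ge n_0$, where $C$ and $n_0$ depend only on $\gamma$ and $\tau$. Hence
$D\tilde v$ has norm at most $1/4$ on $D_{r-2\delta}$. By the contraction
principle, $\Id+\tilde v$ has a holomorphic inverse on $D_{r-3\delta}$, which moves
points by at most $\delta/4$. Therefore
\[
\Id+g'=(\Id+\tilde v)^{-1}\circ(\Id+g)\circ(\Id+v)
\]
is defined on $D_{r-4\delta}$, and $|g'|\le3\delta/4\le1$ there.
Equation~\eqref{hom} gives $g'=O(2n+1)$. Since
$(\Id+v)\circ\Lambda=\Lambda\circ(\Id+\tilde v)$, we have the equality of germs
\[
(\Id+v)^{-1}\circ F\circ(\Id+v)=\Lambda\circ(\Id+g').
\]
This map is again formally linearizable over $\mathcal B$.

Now enlarge $n_0$ so that $\sum_{\nu\ge0}4(2^\nu n_0)^{-1/2}<1/2$. Conjugating $F$
by the Taylor polynomial of degree $n_0$ of a formal linearization, and then by a
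homothety, we get the above hypotheses with $n=n_0$ and $r=1$. We can then perform
the step for $n=2^\nu n_0$, $\nu=0,1,\ldots$, and the radii stay above $1/2$. The
compositions $(\Id+v_0)\circ\cdots\circ(\Id+v_\nu)$ of the resulting changes map
$D_{1/2}$ into $D_1$, and each of their Taylor coefficients is eventually constant.
By Cauchy's inequalities the limit series converges on $D_{1/2}$, and it linearizes
$F$.
\end{proof}

\begin{nota}\label{real}
If a real map $F$ is holomorphically linearizable, then it is real analytically
linearizable. Indeed, if $\Phi\circ F=R_\alpha\circ\Phi$ in the coordinates
$(x,y)$, with $\Phi=\Id+O(2)$, then the real part of $\Phi|_{\R^2}$ is tangent to
the identity and satisfies the same equation.
\end{nota}

\subsection{Proof of Theorem~\ref{fam} and Corollary~\ref{isol}}

\begin{proof}[Proof of Theorem~\ref{fam}]
Statement (iii) clearly implies (ii), and it implies (i) by
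Corollary~\ref{percond}.

Assume (i) or (ii), and fix $k$. We claim that the zeros of the analytic function
$\alpha\mapsto b_k(F_\alpha)$ accumulate in $J$. In case (i) this follows
from~\eqref{bk}. In case (ii), the denominators in a convergent sequence of
distinct rationals eventually exceed $2k+2$, and then Corollary~\ref{percond}
applies. So in both cases all the $b_k(F_\alpha)$ vanish identically, and all the
Birkhoff constants vanish for every irrational $\alpha\in J$.

Fix $\alpha_0\in J$. The family extends holomorphically to the product of a small
disc $\Omega$ centred at $\alpha_0$ and a neighbourhood of $0\in\C^2$. By
Proposition~\ref{formal} it is formally linearizable over $\mathcal O$. Choose
quadratic irrationals $\beta_1<\alpha_0<\beta_2$ such that the closed square $K$
with diagonal $[\beta_1,\beta_2]$ is contained in $\Omega$. Each
$\alpha\in\partial K$ lies on a line of slope $\pm1$ through one of the $\beta_j$.
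Hence, for $k\ne0$,
\[
\operatorname{dist}(k\alpha,\Z)\ge
\frac{\operatorname{dist}(k\beta_j,\Z)}{\sqrt2}\ge\frac{c}{|k|},
\]
for some $c>0$. On the other hand there is $c'>0$ such that
$|e^{2\pi i\zeta}-1|\ge c'\min(1,\operatorname{dist}(\zeta,\Z))$ for all
$\zeta\in\C$. Thus~\eqref{dio} holds with $\tau=1$. By Proposition~\ref{conv} and
Remark~\ref{real}, $F_{\alpha_0}$ is analytically linearizable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{isol}]
The statement is local in $t$. After a linear change depending analytically on $t$,
we can assume that $DF_t(0)=R_{\alpha(t)}$, with $\alpha(t)$ analytic and not
constant. If some $b_k(F_t)$ is not identically zero, Theorem~\ref{moser} gives
stability outside the zeros of $b_k(F_t)$ and of the functions $\lambda(t)^j-1$,
$1\le j\le2k+2$. Otherwise, Theorem~\ref{fam} gives stability outside the zeros of
$\alpha'(t)$. None of these sets of zeros has an accumulation point.
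\end{proof}

\section{Proof of Theorems \ref{main} and \ref{unif}}\label{secmain}

\subsection{Preliminary results and algebraic families}

We begin by checking the assertions on Noetherian maps made in the Introduction.

\begin{lem}\label{noeth}
The germs that belong to some chain include the analytic germs that are algebraic
over $\R(x,y)$. They are closed under sums, products, reciprocals of units, $\exp$,
$\sin$, $\cos$ and composition. Any finite list of them is the beginning of a
chain.
\end{lem}

\begin{proof}
The pair $(x,y)$ is a chain, and chains can be concatenated and reordered. By the
rules of differentiation, a chain remains a chain after adding a polynomial in its
members. The same is true after adding $e^f$, or $(\sin f,\cos f)$, or $1/f$ when
$f(\bx_0)\ne0$, for a member $f$. If $f_1,f_2$ are members and $\widetilde Y$ is a
chain at the point $(f_1,f_2)(\bx_0)$, we can also add $\widetilde Y(f_1,f_2)$.

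By the theorem of Artin and Mazur~\cite{AM}, see also~\cite[Sec.~8.4]{BCR}, an
algebraic analytic germ is a component of an analytic solution $Y$ of a square
polynomial system $\Phi(x,y,Y)=0$ whose Jacobian $\Delta=\det\partial_Y\Phi$ does
not vanish at the base point. Implicit differentiation shows that
$(x,y,Y,1/\Delta)$ is a chain.
\end{proof}

By a {\it $\Q$-algebraic set} we mean the set of common zeros in $\R^M$ of a
collection of polynomials in $\Q[\ba]$, where $\ba=(a_1,\ldots,a_M)$. The next
lemma will allow us to use the eigenvalue as a parameter.

\begin{lem}\label{arc}
Let $Z$ be a $\Q$-algebraic set and let $c\in\Q[\ba]$. There is a finite set $E_0$
of algebraic numbers such that each $\ba_0\in Z$ with $c(\ba_0)\notin E_0$ lies on
an analytic arc $\ba(t)\in Z$, defined for $t$ near $c(\ba_0)$, with
$c(\ba(t))=t$.
\end{lem}

\begin{proof}
Let $W_0\subset\C^M$ be the set of complex solutions of the equations of $Z$, and
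let $W_{i+1}$ be the singular locus of $W_i$. Then $W_0$ is the union of finitely
many smooth varieties $X_i=W_i\setminus W_{i+1}$, each of them invariant under all
the automorphisms of the field $\C$. Let $E_0$ be the set of critical values of the
restrictions $c|_{X_i}$. It is finite by the algebraic version of Sard's theorem.
It is also invariant under the automorphisms of $\C$, so its elements are
algebraic.

Let $\ba_0\in Z\cap X_i$ with $c(\ba_0)\notin E_0$. Since $X_i$ is invariant under
complex conjugation, $X_i\cap\R^M$ is, near $\ba_0$, a real analytic manifold whose
tangent space spans $T_{\ba_0}X_i$ over $\C$. Hence the differential of $c$ at
$\ba_0$ does not vanish on this manifold, and the implicit function theorem gives
the arc.
\end{proof}

An {\it algebraic family} consists of a $\Q$-algebraic set $\mathcal A$ and, for
each $\ba\in\mathcal A$, an analytic germ $F_\ba$ preserving a density $\rho_\ba$,
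such that:
\begin{enumerate}[(1)]
\item $F_\ba(0)=0$, $\rho_\ba(0)=1$ and $DF_\ba(0)$ is a rotation
$z\mapsto\lambda(\ba)z$;
\item each Taylor coefficient of $F_\ba$ and of $\rho_\ba$ is given on $\mathcal A$
by an element of $\Q[\ba]$;
\item along any analytic arc in $\mathcal A$, the families $F_\ba$ and $\rho_\ba$
are analytic.
\end{enumerate}

\begin{propo}\label{algfam}
For each algebraic family there are an integer $N$ and a finite set $E$ of
algebraic numbers, containing the roots of unity of order at most $2N+2$, with the
following property. Suppose that the constants $B_1,\ldots,B_N$ of $F_\ba$ are
defined and vanish.
\begin{enumerate}[(i)]
\item If $\lambda(\ba)\notin E$, then $F_\ba$ is analytically linearizable, and
$\ba$ is a limit of points of $\mathcal A$ whose maps are periodic.
\item If $\lambda(\ba)\in E$ is not a root of unity, then $F_\ba$ is analytically
linearizable.
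\end{enumerate}
\end{propo}

\begin{proof}
The change~\eqref{darboux} preserves properties (1)--(3), so we can assume that
$\rho_\ba\equiv1$. Each $b_k(F_\ba)$ is then given by a polynomial
$P_k\in\Q[\ba]$. By Hilbert's basis theorem there is $N$ such that
$P_1,\ldots,P_N$ generate the ideal $(P_1,P_2,\ldots)$. Put
\[
Z=\{\ba\in\mathcal A:\ P_1(\ba)=\cdots=P_N(\ba)=0\}.
\]
The parameter in the statement belongs to $Z$. By~\eqref{bk}, at every point of $Z$
with irrational rotation number all the Birkhoff constants vanish.

Apply Lemma~\ref{arc} to $Z$ and to $c=\operatorname{Re}\lambda$, which is an entry
of the matrix $DF_\ba(0)$. Let $E$ be formed by the numbers of modulus one with
real part in $E_0$ and by the roots of unity of order at most $2N+2$.

(i) The point $\ba$ lies on an analytic arc in $Z$ along which
$\lambda=e^{2\pi i\alpha(t)}$, with $\alpha(t)$ analytic and
$\cos2\pi\alpha(t)=t$. Hence $\alpha'(t)\ne0$, and the arc can be parametrized by
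$\alpha$. The resulting family satisfies condition (i) of Theorem~\ref{fam}. So all
its members are analytically linearizable, and those with rational $\alpha$ are
periodic.

(ii) All the Birkhoff constants vanish, so $F_\ba$ is formally linearizable.
Baker's theorem on linear forms in logarithms~\cite[Chap.~3]{Ba} implies that an
algebraic number $\lambda$ of modulus one which is not a root of unity satisfies
$|\lambda^k-1|\ge\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$ and all $k\ne0$. This
use of Baker's theorem is well known, see for instance~\cite{Mc}. Write the
complexification of $F_\ba$ as $\Lambda\circ(\Id+g)$, and apply
Proposition~\ref{conv} with $g$ independent of the parameter and with $K$ reduced
to the rotation number of $F_\ba$. Remark~\ref{real} ends the proof.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{unif}]
We show that, up to affine changes, all the maps in the statement belong to a
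single algebraic family. Affine changes of coordinates and the multiplication of
$\rho$ by a constant do not increase the complexity. Adding zeros to the chain, we
can assume that $n=d$.

Let $\ba$ be formed by a point $\eta\in\R^d$ and by the coefficients of two
polynomial vector fields $U,V$ on $\R^d$ of degree at most $d$. Denote their local
flows by $\varphi_U$ and $\varphi_V$, and put
\[
Y_\ba(x,y)=\varphi_V^{\,y}\big(\varphi_U^{\,x}(\eta)\big).
\]
This function is analytic in $(\ba,x,y)$ near $\{x=y=0\}$, and its Taylor
coefficients in $(x,y)$ belong to $\Q[\ba]$. Any solution of~\eqref{chain} with
$Y(0)=\eta$ equals $Y_\ba$.

Let $F_\ba$ be given by the first two components of $Y_\ba$, and let $\rho_\ba$ be
the third one. Define $\mathcal A$ by the conditions
\[
\eta_1=\eta_2=0,\quad\eta_3=1,\quad DF_\ba(0)\in SO(2),\quad
(\rho_\ba\circ F_\ba)\det DF_\ba=\rho_\ba .
\]
Since $F_\ba(0)=0$, each Taylor coefficient of the last identity is a polynomial
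equation in $\ba$ over $\Q$. So this is the required algebraic family.

Take $N$ and $E$ from Proposition~\ref{algfam}, and let $p_0$ be the largest order
of a root of unity in $E$. Then $p_0\ge2N+2$. If $\lambda^p\ne1$ for
$1\le p\le p_0$, the constants $B_1,\ldots,B_N$ are defined. If one of them is not
zero, Theorem~\ref{moser} applies. Otherwise one of the two cases of
Proposition~\ref{algfam} holds, and $F$ is analytically conjugate to a rotation.
Then the images of the circles are invariant curves and the point is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The map has finite complexity and its multiplier is not a root of unity, so
Theorem~\ref{unif} applies. The last assertion follows from Lemma~\ref{noeth}.
\end{proof}

\begin{nota}
None of the three hypotheses of Theorem~\ref{main} can be dropped. There are
unstable algebraic area-preserving maps with rational rotation
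number~\cite[\S31]{SM}. The real polynomial map $z\mapsto\lambda z+z^2$, which does
not preserve area, is unstable for suitable irrational $\alpha$ by Cremer's
theorem, see~\cite[\S11]{Mi}. Berger's examples~\cite{Be} show that Noetherian
cannot be replaced by analytic.
\end{nota}

\section{On some polynomial maps and algebraic billiards}\label{secappl}

Both applications use the last assertion of Proposition~\ref{algfam}(i). A map
without twist, with multiplier outside $E$, can be approximated by locally periodic
maps of the same family. By analytic continuation these maps are globally periodic,
and it suffices to see that this is impossible.

\subsection{Proof of Proposition \ref{henon}}

We need two facts about a polynomial automorphism $F$ of the plane. Its inverse has
the same degree as $F$, see~\cite{E}. Moreover, by a theorem of Furter~\cite{Fu},
the degrees of the iterates of $F$ are unbounded if and only if
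$\deg F^2>\deg F$.

Let $\mathcal A$ be the set of coefficients of the pairs $(F,G)$ of real polynomial
maps of degree at most $d$ such that
\[
F\circ G=G\circ F=\Id,\qquad F(0)=0,\qquad DF(0)\in SO(2).
\]
The Jacobian of an automorphism is constant, so $\det DF\equiv1$. With
$\rho\equiv1$, we get an algebraic family. Let $N$ and $E$ be given by
Proposition~\ref{algfam}.

After an affine change, a map $F$ as in the statement belongs to this family, and
$\deg F^2>d$. Suppose that $B_1=\cdots=B_N=0$. Then $F$ is a limit of periodic
automorphisms $\widetilde F$ of degree at most $d$. If $\widetilde F$ is close
enough to $F$, then $\deg\widetilde F^2>d\ge\deg\widetilde F$. So the degrees of
the iterates of $\widetilde F$ are unbounded, a contradiction.\qed

\begin{nota}
We do not know whether a map of H\'enon type can have an irrationally elliptic
point with all its Birkhoff constants equal to zero. Proposition~\ref{henon} leaves
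finitely many possible multipliers in each degree. By Theorem~\ref{main}, such a
point would be stable in any case.
\end{nota}

\subsection{Proof of Proposition \ref{bill}}

Rotate the plane so that no side of the periodic orbit is vertical. Near each side
we parametrize the oriented lines by $y=ux+v$. In these coordinates, the area form
preserved by the billiard map has density $(1+u^2)^{-3/2}$. The abscissa $s$ of the
next impact and the reflected line $(u',v')$ are determined by the polynomial
system
\[
g(s,us+v)=0,\qquad \omega_1u'=\omega_2,\qquad u's+v'=us+v,
\]
where $(\omega_1,\omega_2)=|\nabla g|^2(1,u)-2(g_x+ug_y)\nabla g$ is evaluated at
$(s,us+v)$. The Jacobian of this system with respect to $(s,u',v')$ is
$(g_x+ug_y)\,\omega_1$. It does not vanish along the orbit, because the impacts are
transversal and no side is vertical. Hence the return map $F$ is algebraic and
preserves an algebraic density. Stability follows from Theorem~\ref{main}.

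For the second assertion, we take as parameters the coefficients of $g$, the values
of $(u,v,s)$ along the orbit, the reciprocals of the above Jacobians and of $1+u^2$
at these values, and the entries of a matrix in $SL(2,\R)$ that conjugates the
linear part of $F$ to a rotation. The relations that define these numbers are
polynomial equations over $\Q$. By the implicit function theorem, the return map
and its normalized density, written in the centred coordinates given by the matrix,
depend analytically on the parameters. Their Taylor coefficients are polynomials
over $\Q$ in the parameters. So we have an algebraic family.

Suppose that the multiplier is transcendental and that all the Birkhoff constants
vanish. By Proposition~\ref{algfam}(i), there are arbitrarily close parameters for
which the return map is periodic. They correspond to a periodic orbit of the
billiard in a nearby analytic oval with non-vanishing curvature. Its billiard map
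$T$ is analytic on a connected open annulus, and $T^p=\Id$ on an open subset for
some $p\ge1$. Hence $T^p=\Id$ everywhere. This is impossible, since after $p$
reflections an almost tangent trajectory has advanced along the oval by an
arbitrarily small positive length.\qed

\end{document}
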